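\documentclass{amsart}
\usepackage{amssymb, amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{example}{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathrm U}
\newcommand{\TT}{\mathrm T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}
\begin{document}
\title[Coisotropic homogeneous spaces]{Commutativity of invariant differential operators on coisotropic homogeneous spaces}
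\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\g$ be a finite-dimensional Lie algebra, $\h\subset\g$ a subalgebra and $\lambda$ a character of $\h$. We call the triple $(\g,\h,\lambda)$ Lagrangian if the generic $\h$-orbits in $\lambda+\h^\bot$ are Lagrangian in the coadjoint orbits which contain them. We prove that the algebra of invariant differential operators attached to a Lagrangian triple is commutative, and that it remains so after twisting by densities of any weight. This answers, for all Lie groups, a question going back to M.~Duflo. The proof uses the geometry of coisotropic actions and their degenerations. It applies to any finite-dimensional Lie algebra of first order operators, transitive or not, and so also yields a commutativity theorem for restrictions to subalgebras.
\end{abstract}
\maketitle

\section{Introduction}
We fix a finite-dimensional Lie algebra $\g$, a subalgebra $\h\subset\g$ and a character $\lambda$ of $\h$. Neither algebra is assumed to be reductive, solvable or algebraic. Put $\h_\lambda:=\{\eta-\lambda(\eta)\mid\eta\in\h\}\subset\UU(\g)$ and
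$$D(\g,\h,\lambda):=\big(\UU(\g)/\UU(\g)\h_\lambda\big)^\h,\qquad \Gamma_\lambda:=\{f\in\g^*\mid f|_\h=\lambda\}.$$
If these data come from connected groups $H\subset G$, then $D(\g,\h,\lambda)$ is the algebra of invariant differential operators on a line bundle over $G/H$, see~\cite{Ko}. Every $H$-orbit in $\Gamma_\lambda$ is isotropic in the corresponding coadjoint orbit. The classical examples with commutative algebras of invariant operators are the symmetric spaces and the spherical spaces of reductive groups. For both families the generic $H$-orbits in $\Gamma_0$ are Lagrangian.

The question whether this geometric condition forces commutativity for an arbitrary Lie group goes back to M.~Duflo~\cite{Du2}, who considered operators on half-densities. Positive answers have been obtained for several classes of spaces. Symmetric spaces were treated by A.~Lichnerowicz~\cite{Li} and M.~Duflo~\cite{Du1}, and for densities of any weight by A.~Cattaneo and C.~Torossian~\cite{CT}. For nilpotent $G$ commutativity was proved by L.~Corwin and F.~Greenleaf~\cite{CoG}, and the converse by H.~Fujiwara, G.~Lion, B.~Magneron and S.~Mehdi~\cite{FLMM}. For reductive $G$ there are the much more precise results of F.~Knop~\cite{Kn}. L.~Rybnikov settled the case of compact $H$, raised by \`E.~Vinberg~\cite{Vi}, in~\cite{Ry1} and went on to reductive stabilizers in~\cite{Ry2}. The survey~\cite[\S1.2]{To} lists the comparison of classical and quantum commutativity as a fundamental unsolved question, and shows by an example that the Lagrangian condition is not necessary. For $\lambda=0$ commutativity is also stated in~\cite{MS} and~\cite{Sh}. The reason offered in~\cite[Remark 2]{Sh}, without proof, is that all invariant operators come from the center of $\UU(\g)$. This is not so in general, see Example~\ref{Ecenter}.

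In this paper we prove that the Lagrangian condition is always sufficient. As in A.~Petukhov's classification~\cite{Pe} of the bounded reductive subalgebras of $\mathfrak{sl}_n$, one restates the presence of Lagrangian orbits as coisotropy of a cotangent bundle and then passes to a degeneration. We combine this with the reduction along abelian and Heisenberg ideals, which is standard in the orbit method~\cite{Di} and was applied to coisotropic actions in~\cite{Ry1} and~\cite{VY}. In our setting coisotropy itself need not survive the degeneration. We show that the dimension of the generic coadjoint orbit does survive, and we recover the remaining information from delta functions on the orbits of Borel subalgebras.

\section{Basic definitions and statement of results}
We work over $\CC$, except in Corollaries~\ref{Creal} and~\ref{Cexp}. Manifolds are complex and connected, and functions and differential operators are holomorphic. We write $\OO(M)$ and $\DD(M)$ for the algebras of functions and of differential operators on $M$. A property holds at a {\it generic} point if it holds on a dense open subset.

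\begin{definition}
The triple $(\g,\h,\lambda)$ is {\it Lagrangian} if $\dim\h\cdot f=\frac12\dim\g\cdot f$ for generic $f\in\Gamma_\lambda$.
\end{definition}
\begin{definition}
We denote by $\Lambda(\g,\h)\subset\h^*$ the linear span of the characters by which $\h$ acts on $\h$-stable lines in finite-dimensional $\g$-modules.
\end{definition}
Taking top exterior powers one sees that $\Lambda(\g,\h)$ contains the trace of $\h$ on every $\h$-subquotient of a finite-dimensional $\g$-module. In particular it contains $\tr\ad_{\g/\h}$. For linear algebraic groups $H\subset G$ it contains the differentials of all algebraic homomorphisms $H\to\CC^\times$.

Our main result is as follows.
\begin{theorem}\label{T1}
If the triple $(\g,\h,\lambda)$ is Lagrangian, then $D(\g,\h,\lambda+\nu)$ is commutative for every $\nu\in\Lambda(\g,\h)$.
\end{theorem}
The proof is an induction which leaves the class of homogeneous spaces, so we need a wider framework.
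\begin{definition}
A {\it realization} of $\g$ on a manifold $M$ is a homomorphism of Lie algebras $\tau:\g\to\DD(M)$ of the form $\tau(\xi)=v_\xi+\varphi_\xi$, where $v_\xi$ is a vector field and $\varphi_\xi$ is a function. Its {\it moment map} $\mu:\TT^*M\to\g^*$ has the components $\mu_\xi(o,p)=p(v_\xi(o))+\varphi_\xi(o)$, where $o\in M$, $p\in\TT_o^*M$. We call $\tau$ {\it coisotropic} if the Hamiltonian fields of the functions $\mu_\xi$ span a coisotropic subspace at a generic point of $\TT^*M$. The centralizer of $\tau(\g)$ in $\DD(M)$ is denoted by $C(\tau)$.
\end{definition}
\begin{definition}
A linear map $c:\g\to\OO(M)$ is an {\it elementary twist} of $\tau$ if there are a finite-dimensional $\g$-module $W$ and a nowhere vanishing map $w:M\to W$ such that
\begin{equation}\label{twist}
v_\xi(w)+\xi\cdot w=c_\xi\, w\qquad(\xi\in\g).
\end{equation}
A {\it twist} is a linear combination of elementary twists with complex coefficients.
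\end{definition}
By (\ref{twist}) a twist satisfies $v_\xi(c_\eta)-v_\eta(c_\xi)=c_{[\xi,\eta]}$, so $\tau+c$ is again a realization.
\begin{theorem}\label{T2}
Let $\tau$ be a coisotropic realization of a finite-dimensional Lie algebra and $c$ a twist of $\tau$. Then $C(\tau+c)$ is commutative.
\end{theorem}
One ingredient of the proof is a rigidity property of moment maps, which we state separately.
\begin{proposition}\label{Prig}
Let $\fl$ be a semisimple Lie algebra, $X$ a symplectic manifold, and $\mu^t:X\to\fl^*$ Poisson maps depending holomorphically on a point $t$ of a disc. Then the largest dimension of a coadjoint orbit meeting $\mu^t(X)$ does not depend on $t$.
\end{proposition}
Theorems~\ref{T1} and~\ref{T2} have the following consequences.
\begin{corollary}\label{Creal}
Let $G$ be a real Lie group, $H$ a closed subgroup, and $\mathcal L$ the line bundle on $G/H$ defined by a character of $H$ with differential $\lambda$. If $(\g_\CC,\h_\CC,\lambda)$ is Lagrangian, then the invariant differential operators on $\mathcal L$-valued densities of any fixed complex weight commute. In particular, if $G$ acts coisotropically on $\TT^*(G/H)$, then the invariant differential operators on $G/H$ commute.
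\end{corollary}
\begin{corollary}\label{Cexp}
Let $G$ be an exponential solvable group and $\chi$ a unitary character of a closed connected subgroup $H$. If $\mathrm{Ind}_H^G\chi$ has finite multiplicities almost everywhere, then its algebra of invariant differential operators is commutative.
\end{corollary}
\begin{corollary}\label{Cres}
Let $\fp$ be a polarization of $\g$ at $f\in\g^*$, let $\nu\in\Lambda(\g,\fp)$, and let $J\subset\UU(\g)$ be the annihilator of the module induced from the character $f|_\fp+\nu$. Suppose that a subalgebra $\fk\subset\g$ acts coisotropically on the coadjoint orbit of $f$.\\
a) The algebra $(\UU(\g)/J)^\fk$ is commutative.\\
b) If $\fk$ is reductive in $\g$, then every simple $(\g,\fk)$-module annihilated by $J$ is multiplicity-free over $\fk$.
\end{corollary}
For solvable $\g$ every primitive ideal is of this form~\cite[Ch.~6]{Di}. For nilpotent groups a) is due to A.~Baklouti and H.~Fujiwara~\cite{BF}. For reductive $\g$ compare~\cite{Pe} and the work of M.~Kitagawa~\cite{Ki}.

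The examples in the Appendix show that $\nu$ in Theorem~\ref{T1} cannot be an arbitrary character and that the converse of the theorem fails. We do not treat the variant of the question in which one assumes only that the polynomial invariants on $\Gamma_\lambda$ Poisson-commute.

\section{Preliminaries on symplectic geometry}
Let $(X,\omega)$ be a symplectic manifold of dimension $2n$. Our sign conventions are $H_F=\{F,\cdot\}$ and $\omega(H_F,\cdot)=\mathrm dF$. On a cotangent bundle $\{p_i,q_j\}=\delta_{ij}$, so that the moment map of a realization is Poisson. The form on a coadjoint orbit $O$ is $\omega_O(\xi\cdot f,\eta\cdot f)=f([\xi,\eta])$.

Let $\mu:X\to\g^*$ be a Poisson map. We write $H_\xi$ for the Hamiltonian field of $\mu_\xi$, and $E=E_x\subset\TT_xX$ for the span of the vectors $H_\xi(x)$. Then $\ker\mathrm d\mu=E^\bot$ and $\mathrm d\mu(H_\xi)=-\xi\cdot\mu(x)$. Define $m=m(\mu)$ and $d=d(\mu)$ by the equalities
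$$2m=\operatorname{rk}\omega|_E=\dim\g\cdot\mu(x),\qquad d=\dim(E\cap E^\bot)$$
at a generic point $x$. These numbers do not change if $X$ is replaced by an open subset. We have $\dim E=2m+d$, so $E$ is generically coisotropic if and only if
\begin{equation}\label{nmd}
n=m+d.
\end{equation}

Let now $\fl$ be semisimple, with adjoint group $L$, Borel subalgebra $\fb$, Cartan subalgebra $\ft\cong\fb/[\fb,\fb]$ and Weyl group $\mathcal W$. The spaces $\fb/[\fb,\fb]$ for different $\fb$ are canonically identified. Denote by $\psi:\fl^*\to\ft^*/\mathcal W$ the quotient map. Each fiber of $\psi$ consists of finitely many orbits. Every $f\in\fl^*$ vanishes on $[\fb,\fb]$ for some $\fb$, and then $\psi(f)$ is the class of $f|_\fb$.

\begin{theorem}[{see~\cite[Thm.~3.3.7 and Prop.~1.3.30]{ChG}}]\label{Tiso}
Let $O\subset\fl^*$ be a coadjoint orbit and $\chi$ a character of $\fb$. Then every subvariety of $\{f\in O\mid f|_\fb=\chi\}$ is isotropic in $O$.
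\end{theorem}

\begin{lemma}\label{Lfib}
Let $\mu:X\to\fl^*$ be a Poisson map and $\chi:X\to\ft^*$ a holomorphic lift of $\psi\circ\mu$. For generic $x$, the local fiber of $\chi$ through $x$ is mapped by $\mu$ into one orbit, and $\ker\mathrm d\chi=E+E^\bot$. In particular, the generic rank of $\chi$ is $d(\mu)$.
\end{lemma}
\begin{proof}
Near a generic point $\mu$ and $\chi$ have constant rank, and the image of $\mu$ meets only orbits of dimension $2m$. A connected local fiber of $\chi$ is mapped into a finite union of such orbits, hence into one of them. So $\ker\mathrm d\chi\subset\mathrm d\mu^{-1}(\fl\cdot\mu(x))=E+E^\bot$. Conversely, $\psi\circ\mu$ is constant along the flows of the fields $H_\xi$ and on the local fibers of $\mu$. As $\mathcal W$ is finite, the same is true of $\chi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prig}]
Put $m=\max_t m(\mu^t)$. This value is attained for all $t$ outside a discrete set. It suffices to show that $m_0:=m(\mu^0)\ge m$. We may shrink $X$ and the disc and substitute $t^k$ for $t$.

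We first arrange that $\mu^t(x)=g(x,t)\cdot\beta(x,t)$ with holomorphic maps $g$ to $L$ and $\beta$ to $[\fb,\fb]^\bot$. Let $\mathcal M$ be the field of meromorphic germs at a point of $X\times\{0\}$. The element $\mu\in\fl^*\otimes\mathcal M$ vanishes on the nilradical of a Borel subalgebra defined over a finite extension of $\mathcal M$. This extension is generated by a root of a monic polynomial with holomorphic coefficients and nonzero discriminant. Near a generic point of $X\times\{0\}$ the discriminant has no zeros with $t\ne0$, so there the root becomes holomorphic after a substitution $t\mapsto t^k$. We obtain a meromorphic map to the flag variety. It is holomorphic outside a subset of codimension two, hence near a generic point of $X\times\{0\}$. A local lift to $L$ is the required map $g$.

For fixed $t$ put $\chi=\beta|_\fb$, $\theta=g^{-1}\mathrm dg$ and
$$\sigma_t=\omega-\mathrm d\langle\beta,\theta\rangle,$$
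where the differentials are taken along $X$. This 2-form is holomorphic in $(x,t)$. We claim that for every $t$ and generic $x$
\begin{equation}\label{sigma}
\sigma_t(E,E+E^\bot)=0,\qquad\sigma_t|_{E^\bot}=\omega|_{E^\bot}.
\end{equation}
Let $F$ be the local fiber of $\chi$ through $x$. By Lemma~\ref{Lfib} both $\mu^t$ and $\beta$ map $F$ into one orbit $O$. For tangent vectors $u_1,u_2$ to $F$ write $\theta(u_i)=a_i$ and $\mathrm d\beta(u_i)=b_i\cdot\beta$. Then $\mathrm d\mu^t(u_i)=g\cdot((a_i+b_i)\cdot\beta)$, and the Maurer--Cartan equation gives
$$\mathrm d\langle\beta,\theta\rangle(u_1,u_2)=-\beta\big([b_1,a_2]+[a_1,b_2]+[a_1,a_2]\big)=\big(\beta^*\omega_O-(\mu^t)^*\omega_O\big)(u_1,u_2).$$
By Theorem~\ref{Tiso} the form $\beta^*\omega_O$ vanishes on $F$. Hence $\sigma_t=\omega+(\mu^t)^*\omega_O$ on $\TT_xF=E+E^\bot$. This proves the second equality in (\ref{sigma}). If $u\in\TT_xF$ and $\mathrm d\mu^t(u)=\eta\cdot f$, where $f=\mu^t(x)$, then $\omega(H_\xi,u)=f([\xi,\eta])=-(\mu^t)^*\omega_O(H_\xi,u)$. This proves the first.

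Suppose that $m(\mu^t)=m$. Then $E$ has dimension $2m+d$ and is $\sigma_t$-orthogonal to a subspace of codimension $d$, so $\dim\ker\sigma_t\ge2m$. By continuity
\begin{equation}\label{rank}
\operatorname{rk}\sigma_0\le2(n-m)
\end{equation}
at all points of $X$. This holds for every choice of $g$ and $\beta$.

Now take $t=0$, fix a generic $x$ and put $d_0=d(\mu^0)$. For a holomorphic map $h:X\to\ft$ we may replace $(g,\beta)$ by $(ge^h,e^{-h}\cdot\beta)$. This replaces $\sigma_0$ by $\sigma_0-\sum\mathrm d\chi_i\wedge\mathrm dh_i$, where $\chi_i$ and $h_i$ are the components in dual bases. Number them so that $\mathrm d\chi_1,\dots,\mathrm d\chi_{d_0}$ are independent at $x$. Take $h_i=0$ for $i>d_0$, and choose the other $h_i$ so that their differentials are independent on $E\cap E^\bot$. The common kernel of all $\mathrm d\chi_i$ and $\mathrm dh_i$ is a complement to $E\cap E^\bot$ in $E+E^\bot$. By (\ref{sigma}) the rank of $\sigma_0$ on it is $2(n-m_0-d_0)$. Thus
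$$\sigma_0^{\,n-m_0-d_0}\wedge\bigwedge_{i\le d_0}(\mathrm d\chi_i\wedge\mathrm dh_i)\ne0.$$
Up to a nonzero factor this is the coefficient of $z^{d_0}$ in $(\sigma_0-z\sum\mathrm d\chi_i\wedge\mathrm dh_i)^{n-m_0}$. So for some $z\in\CC$ the form corresponding to $zh$ has rank at least $2(n-m_0)$. Now (\ref{rank}) gives $m_0\ge m$.
\end{proof}

\section{Preliminaries on realizations}
Restriction to a connected open subset is injective on $\DD(M)$ and preserves coisotropy. Conjugation of $\tau$ by an invertible function changes $\mu$ by a symplectic automorphism of $\TT^*M$. We use both operations freely.

\begin{lemma}\label{Lnorm}
In proving Theorem~\ref{T2} for manifolds of a given dimension one may assume the following.\\
a) The map $\tau$ is an inclusion $\g\subset\DD(M)$, and $1\in\g$.\\
b) For each pair $(W,w)$ entering $c$, the radical $\rad\g$ acts on $W$ by zero, and $\varepsilon(w)=1$ for some $\varepsilon\in W^*$.
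\end{lemma}
\begin{proof}
By (\ref{twist}) the span of $w(M)$ is a submodule. Passing to a simple quotient of it and shrinking $M$, we make $W$ simple. The ideal $\g_0=\{\xi\mid v_\xi=0\}$ has an eigenvector in $W$ by (\ref{twist}), and $\rad\g$ has one by Lie's theorem. Weight spaces of ideals are submodules, so both ideals act by scalars. Tensor $W$ with the character which makes all traces zero. Then both ideals act by zero. This changes $c$ by constants and does not affect $C(\tau+c)$.

Choose $\varepsilon$ and shrink $M$ so that $\varepsilon(w)=e^F$. Dividing $w$ by $e^F$ changes the elementary twist by $-v_\xi(F)$, which amounts to conjugating $\tau+c$ by a power of $e^F$. Finally, $\g_0$ annihilates all the modules $W$ and $c$ vanishes on $\g_0$. So these data descend to $\tau(\g)$ and extend by zero to $\tau(\g)+\CC$.
\end{proof}
From now on a) and b) are assumed. For an elementary twist we then have $c_\xi=\varepsilon(\xi\cdot w)$. Consequently
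\begin{equation}\label{rad}
c_\xi=0\quad\text{and}\quad v_\xi(w)=0\qquad\text{for }\xi\in\rad\g.
\end{equation}

\begin{lemma}\label{Lform}
Let $\fn\subset\g$ be an ideal with $[\fn,\fn]\subset\CC$. After conjugation and shrinking, $M$ is a product of polydiscs $M'\times Y$ with coordinates $q_1,\dots,q_r$ and $y$ in which the following holds.\\
a) The ideal $\fn$ contains operators $e_i=\partial_{q_i}+l_i(q)$, $1\le i\le r$, where the $l_i$ are linear forms.\\
b) Every $\eta\in\fn$ is of the form $\sum\alpha_i^\eta(y)\partial_{q_i}+\varphi_\eta$, where $\deg_q\varphi_\eta\le1$.\\
c) Every $\xi\in\g$ is of the form $u_\xi+\sum A^\xi_{ij}(y)q_j\partial_{q_i}+\sum a^\xi_i(y)\partial_{q_i}+\varphi_\xi$, where $u_\xi$ is a vector field on $Y$ and $\deg_q\varphi_\xi\le2$.\\
d) The maps $w$ and the functions $c_\xi$ depend on $y$ only, and the operators in $C(\tau+c)$ are polynomial in $q$.\\
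If $\fn$ is abelian, then $l_i=0$, $\deg_q\varphi_\eta\le0$ and $\deg_q\varphi_\xi\le1$.
\end{lemma}
\begin{proof}
The fields $v_\eta$, $\eta\in\fn$, commute. Let $r$ be their generic rank. Choose $e_1,\dots,e_r\in\fn$ with independent fields and coordinates in which $e_i=\partial_{q_i}+\varphi_i$. The numbers $b_{ij}=[e_i,e_j]$ equal $\partial_{q_i}\varphi_j-\partial_{q_j}\varphi_i$. Put $l_i=-\frac12\sum_jb_{ij}q_j$. Then $\varphi_i-l_i=\partial_{q_i}F$ for some $F$, and conjugation by $e^F$ gives a).

For any operator $a$ we have $[e_i,a]=\partial a/\partial q_i+[l_i,a]$, where the derivative is applied to the coefficients. For $\eta\in\fn$ the field $v_\eta$ is a combination of the $\partial_{q_i}$, and $[e_i,\eta]$ is a constant, which is zero in the abelian case. This gives b). For $\xi\in\g$ the operators $[e_i,\xi]$ are of the form b). This gives c).

The first part of d) follows from (\ref{rad}), since $\fn\subset\rad\g$. If $a\in C(\tau+c)$, then $\partial a/\partial q_i=-[l_i,a]$. So the $q$-derivatives of the coefficients of order $j$ are linear combinations of the coefficients of order $j+1$. Descending induction on $j$ finishes the proof.
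\end{proof}
In this situation all the data extend to $M=\CC^r\times Y$, and $C(\tau+c)$ lies in the algebra
$$\mathcal A:=\CC[q,\partial_q]\otimes\DD(Y).$$

The next statement is well known, compare~\cite[\S4.6]{Di}.
\begin{lemma}\label{Lheis}
Suppose that every abelian ideal of $\g$ lies in $\CC$. Then $\g=\fl\oplus V\oplus\CC$, where $\fl$ is a semisimple subalgebra, $[\fl,V]\subset V$, and the bracket on $V$ is a nondegenerate form with values in $\CC$. Here $\fl$ and $V$ may be zero.
\end{lemma}
\begin{proof}
Let $\fn$ be the largest nilpotent ideal. Its center is $\CC$. If $\fn$ had class at least three, the next to last nonzero term of its lower central series would be an abelian ideal not central in $\fn$. Hence $[\fn,\fn]\subset\CC$, and the bracket is a $\g$-invariant skew form on $\fn/\CC$. For a submodule $N\subset\fn/\CC$ the preimage of $N\cap N^\bot$ is an abelian ideal, so $N$ is nondegenerate. Thus $\fn/\CC$ is an orthogonal sum of simple nondegenerate submodules. On each of them $\rad\g$ acts by scalars and preserves the form, so it acts by zero. Since $[\g,\rad\g]\subset\fn$, the radical is nilpotent and equals $\fn$. It remains to take a Levi subalgebra $\fl$ and an $\fl$-stable complement to $\CC$ in $\fn$.
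\end{proof}

\begin{lemma}\label{Ldelta}
Let $\xi\mapsto v_\xi+\phi_\xi$ be any realization of a Lie algebra $\mathfrak q$ on $M$. Let $R$ be the local orbit of a point $o$, and put $\mathfrak q_o=\{\xi\mid v_\xi(o)=0\}$. For $\xi\in\mathfrak q_o$ let $j(\xi)$ be the trace of the Jacobian matrix of $v_\xi$ on $\TT_oM/\TT_oR$. Suppose that a character $\alpha$ of $\mathfrak q$ satisfies $\alpha(\xi)=\phi_\xi(o)-j(\xi)$ on $\mathfrak q_o$. Then some $\DD(M)$-module contains a vector $\delta\ne0$ on which $\mathfrak q$ acts by $\alpha$ and which is annihilated by all functions vanishing on $R$.
\end{lemma}
\begin{proof}
Let $R$ be given near $o$ by the vanishing of coordinates $z_i$, and consider the module $\OO(R)[\partial_z]$ of delta functions along $R$. Since $v_\xi(z_i)$ vanishes on $R$, the operator $v_\xi+\phi_\xi-\alpha(\xi)$ preserves $\OO(R)$ and acts there as $v_\xi+\phi'_\xi$, where $\phi'_\xi=\phi_\xi-\alpha(\xi)-\sum_i\partial_{z_i}(v_\xi(z_i))$. By assumption $\phi'_\xi(o)=0$ for $\xi\in\mathfrak q_o$. The fields $v_\xi-\phi'_\xi\partial_t$ define an action of $\mathfrak q$ on $R\times\CC$, and the stabilizer of $(o,0)$ is $\mathfrak q_o$. So the local orbit of $(o,0)$ is the graph of a function $F$ with $v_\xi(F)=-\phi'_\xi$. Shrink $R$ and take $\delta=e^F$.
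\end{proof}

\section{Proof of Theorem~\ref{T1}}
We prove Theorem~\ref{T2} by induction on $n=\dim M$, the case $n=0$ being trivial. Let $\tau$ be coisotropic, let $\tau$ and $c$ be as in Lemma~\ref{Lnorm}, and put $C=C(\tau+c)$. There are two cases.

\begin{proposition}\label{Pab}
Suppose that $\g$ has an abelian ideal $\fa\not\subset\CC$ and that Theorem~\ref{T2} holds in dimensions less than $n$. Then $C$ is commutative.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{Lform} to $\fa$, and let $p_i$ be the momentum conjugate to $q_i$. The symplectic substitution $p_i\mapsto q_i$, $q_i\mapsto-p_i$ takes each $\mu_\xi$ to a function which is again affine on the fibers of $\TT^*M$. These functions form the moment map of a coisotropic realization $\tau'$ on $\CC^r\times Y$, whose vector fields $v'_\xi$ still project to $u_\xi$. Let $\mathcal F$ be the automorphism of $\mathcal A$ with $\partial_{q_i}\mapsto q_i$, $q_i\mapsto-\partial_{q_i}$. Since $\mathcal F(q_j\partial_{q_i})=-q_i\partial_{q_j}-\delta_{ij}$, we have
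$$\mathcal F(\xi+c_\xi)=\tau'(\xi)+c'_\xi,\qquad c'_\xi:=c_\xi-\tr A^\xi.$$

We check that $c'$ is a twist of $\tau'$. For $c$ this is clear, since the maps $w$ depend on $y$ only. Regard the coefficients in Lemma~\ref{Lform}~b) as maps $\alpha_i:Y\to\fa^*$. Comparing the coefficients of $\partial_{q_i}$ in $[\xi,\eta]$ for $\eta\in\fa$, we get $u_\xi(\alpha_i)+\xi\cdot\alpha_i=\sum_jA^\xi_{ij}\alpha_j$. So $\alpha_1\wedge\dots\wedge\alpha_r$ satisfies (\ref{twist}) with the factor $\tr A^\xi$. It vanishes nowhere because $\alpha_i^{e_j}=\delta_{ij}$.

It now suffices to show that $C':=C(\tau'+c')$ is commutative. The twist $c'$ vanishes on $\fa$, and $\tau'(\fa)$ consists of functions, not all constant. Choose a maximal set $s_1,\dots,s_k\in\tau'(\fa)$ with generically independent differentials, so that $k\ge1$. Shrink $M$ to a product of polydiscs $S\times N$, where the $s_i$ are the coordinates on $S$. All elements of $\tau'(\fa)$ are then functions on $S$. This applies in particular to $v'_\xi(s_i)=[\tau'(\xi),s_i]$.

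For $s\in S$ let $\g_s$ consist of those $\xi$ for which all $v'_\xi(s_i)$ vanish at $s$. It is the subalgebra of elements tangent to $\{s\}\times N$. By restriction we get a realization $\tau_s$ of $\g_s$ on $N$ and a twist $c_s$ of it. The operators in $C'$ commute with the $s_i$ and hence contain no derivatives along $S$. So restriction gives homomorphisms $C'\to C(\tau_s+c_s)$.

Let $x\in\TT^*M$ be a point over $s$ at which the space $E$ of $\tau'$ is coisotropic. The Hamiltonian vectors of the $s_i$ span an isotropic subspace $E_0\subset E$, and $E_0^\bot/E_0$ is the tangent space to $\TT^*N$ at the projection of $x$. The space $E\cap E_0^\bot$ consists of the vectors $H_\xi$ with $\xi\in\g_s$, and these project to the Hamiltonian vectors of $\tau_s$. The orthogonal complement of $(E\cap E_0^\bot)/E_0$ is $(E^\bot+E_0)/E_0$, which is contained in it. The points $x$ in question fill a dense open set. Hence $\tau_s$ is coisotropic for all $s$ in a dense subset of $S$. By induction the commutator of two elements of $C'$ vanishes on the corresponding fibers, and therefore it is zero.
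\end{proof}

\begin{proposition}\label{Pheis}
Suppose that every abelian ideal of $\g$ lies in $\CC$. Then $C$ is commutative.
\end{proposition}
\begin{proof}
Write $\g=\fl\oplus V\oplus\CC$ as in Lemma~\ref{Lheis} and apply Lemma~\ref{Lform} to $V\oplus\CC$. Shrink $Y$ to a product of polydiscs $S\times N$ such that the fields $u_\xi$, $\xi\in\fl$, span $\TT N$ at every point. Let $s_1,\dots,s_k$ ($k\ge0$) be the coordinates on $S$. Then $\OO(S)\subset C$, and the fields $v_\xi$, $\xi\in\g$, span $\ker\mathrm ds$ at every point of $M=\CC^r\times Y$. Put $X=\TT^*M$, $m=m(\mu)$ and $d=d(\mu)$.

\smallskip\noindent{\it Step 1: splitting off $V$.}
For $\xi\in\fl$ let $Q_\xi\in\mathrm S^2V$ be the element with $\{Q_\xi,v\}=[\xi,v]$ for $v\in V$, and let $\hat Q_\xi\in\mathcal A$ be its symmetrization. Put
$$\pi(\xi)=\xi+c_\xi-\hat Q_\xi,\qquad\mu'_\xi=\mu_\xi-Q_\xi(\mu|_V).$$
The operators $\pi(\xi)$ commute with $V$, and $[\hat Q_\xi,\hat Q_\eta]=\hat Q_{[\xi,\eta]}$. Hence $\pi$ extends to a homomorphism $\UU(\fl)\to\mathcal A$, and $C$ is the centralizer of $\pi(\fl)$ and $V$. In particular, $\pi$ maps the center $\mathrm Z(\fl)$ of $\UU(\fl)$ to the center of $C$. Likewise $\mu':X\to\fl^*$ is a Poisson map whose components commute with the $\mu_v$, $v\in V$. So $E$ is the orthogonal sum of the corresponding space for $\mu'$ and a nondegenerate space of dimension $\dim V$. This gives
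$$2m=2m(\mu')+\dim V,\qquad d=d(\mu').$$

\smallskip\noindent{\it Step 2: passing to symbols.}
Filter $\mathcal A$ by giving degree 0 to $\OO(Y)$, degree 1 to $q$ and $\partial_q$, and degree 2 to $\partial_y$. Then $[\mathcal A_i,\mathcal A_j]\subset\mathcal A_{i+j-2}$. The algebra $\gr\mathcal A$ is the Poisson subalgebra $\OO(Y)[\zeta]$ of $\OO(X)$, where $\zeta$ denotes the coordinates $q$ together with all the momenta. Thus $\mathcal A$ is a domain. We write $\bar a$ for the symbol of $a\ne0$. By Lemma~\ref{Lform}, $V\subset\mathcal A_1$ and $\pi(\fl)\subset\mathcal A_2$.

Multiply the homogeneous component of degree $j$ of $\mu'_\xi$ by $t^{2-j}$, for $j=0,1,2$. As the bracket has degree $-2$, we obtain Poisson maps $\mu^t:X\to\fl^*$ for $t\in\CC$. Here $\mu^1=\mu'$, and $\mu^0_\xi$ is the class of $\pi(\xi)$ in $\gr_2\mathcal A$. Proposition~\ref{Prig} gives $m(\mu^0)=m(\mu')$. The classes in $\gr_1\mathcal A$ of the elements of $V$ commute with the $\mu^0_\xi$ and have the same brackets as these elements. Hence at a generic point the span of the Hamiltonian vectors of all these functions contains a nondegenerate subspace of dimension $2m$. The symbols of elements of $C$ commute with these functions. By (\ref{nmd}) their Hamiltonian vectors therefore lie in a symplectic space of dimension $2d$. We conclude:

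\smallskip
$(*)$ {\it A family of pairwise Poisson-commuting elements of $\gr C$ with generically independent differentials has at most $d$ members.}

\smallskip\noindent{\it Step 3: an upper bound for the Casimir operators.}
The Hamiltonian field of $\mu^0_\xi$ projects to $u_\xi$. So an element of $\gr C$ which vanishes over $S\times\{0\}$ vanishes on an open subset of $X$ and is zero. Restriction thus embeds $\gr C$ into $\OO(S)[\zeta]$ as a graded $\OO(S)$-algebra. Let $K$ be the field of fractions of $\OO(S)$. If elements of $\gr C$ are algebraically independent over $K$, then by the Jacobian criterion their differentials and $\mathrm ds_1,\dots,\mathrm ds_k$ are generically independent.

Identify $\mathrm Z(\fl)$ with $\CC[\ft^*]^{\mathcal W}=\CC[z_1,\dots,z_\ell]$ by the Harish-Chandra isomorphism. Let $Z$ be the image and $I$ the kernel of the homomorphism
$$\OO(S)[z_1,\dots,z_\ell]\to C,\qquad F\mapsto\hat F=F(s,\pi(z)).$$
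The ideal $I$ is prime and $I\cap\OO(S)=0$. Let $e$ be the transcendence degree of $K\otimes_{\OO(S)}Z$ over $K$.

We claim that there are $a_1,\dots,a_e\in Z$ whose symbols are algebraically independent over $K$. Monomials in $e$ independent elements of $Z$ show that $\dim_KK\otimes(Z\cap\mathcal A_j)$ grows at least as a positive multiple of $j^e$. This number is also the dimension of the part of degree at most $j$ of $K\otimes\gr Z\subset K[\zeta]$. So it is the number of leading exponents, for a fixed monomial order, of homogeneous elements of $\gr Z$ of degree at most $j$. A subspace of dimension less than $e$ contains too few lattice points of degree at most $j$. Hence $e$ of these exponents are linearly independent, which proves the claim. Applying $(*)$ to $s_1,\dots,s_k,\bar a_1,\dots,\bar a_e$, we get
\begin{equation}\label{upper}
k+e\le d.
\end{equation}

\smallskip\noindent{\it Step 4: eigenvalues of the Casimir operators.}
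We show that there is a finite set $\Xi\subset\ft^*$ with the following property.

\smallskip
$(**)$ {\it For every $x\in X$ and every $\chi\in\ft^*$ representing $\psi(\mu'(x))$ there is $\kappa\in\Xi$ such that $F(s(x),z(\chi+\kappa))=0$ for all $F\in I$.}

\smallskip
Since $\Xi$ may be taken $\mathcal W$-stable, it is enough to treat one representative $\chi$. Let $o\in M$ be the projection of $x$ and $f=\mu(x)$. Applying to $\fl$ and $V$ a suitable automorphism $\exp\ad v$, $v\in V$, we arrange that $f|_V=0$. This changes neither $\pi$ nor $\mu'$, since they commute with $V$. Now $f|_\fl=\mu'(x)$. Choose a Borel subalgebra $\fb\subset\fl$ with $f([\fb,\fb])=0$ and put $\chi=f|_\fb$. By Lie's theorem there is a $\fb$-stable Lagrangian subspace $V_+\subset V$. Then $\mathfrak q=\fb\oplus V_+$ is a solvable subalgebra. We regard elements of $\ft^*$ as characters of $\mathfrak q$ vanishing on $V_+$, so that $f|_{\mathfrak q}=\chi$. The elements of $V_+$ act nilpotently on $\g$ and on the modules $W$ entering $c$. Hence the weights of $\mathfrak q$ in these modules are just the weights of $\fl$.

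We apply Lemma~\ref{Ldelta} to the restriction of $\tau+c$ to $\mathfrak q$. On $\mathfrak q_o$ we have $\varphi_\xi(o)=f(\xi)=\chi(\xi)$. By (\ref{twist}) each $w(o)$ is an eigenvector of $\mathfrak q_o$. So $\xi\mapsto c_\xi(o)$ is the restriction of a combination, with fixed coefficients, of one weight from each module $W$. The Jacobian matrix of $v_\xi$, $\xi\in\mathfrak q_o$, acts on $\ker\mathrm ds\cong\g/\g_o$ as $-\ad\xi$. It acts on $\TT_oM/\ker\mathrm ds$ by zero, because $v_\xi(s_i)=0$. So $-j(\xi)$ is the trace of $\ad\xi$ on $\g/(\g_o+\mathfrak q)$. By the Jordan--H\"older theorem it is the restriction of the sum of some of the weights of $\g$, counted with multiplicity.

Thus the hypothesis of Lemma~\ref{Ldelta} holds for $\alpha=\chi+\kappa_1$, where $\kappa_1$ belongs to a finite set independent of $x$. We obtain a vector $\delta$ of weight $\chi+\kappa_1$ with $V_+\delta=0$. As $s$ is constant on the orbit of $o$, the algebra $\OO(S)$ acts on $\delta$ by evaluation at $s(x)$. For $\xi\in\fb$ we have $Q_\xi\in V\cdot V_+$, and therefore $\hat Q_\xi\delta=-\frac12\tr(\ad\xi|_{V_+})\delta$. So $\delta$ is a highest weight vector for $\pi(\fl)$ of weight $\chi+\kappa_1+\frac12\tr\ad|_{V_+}$. Let $\kappa$ be the sum of $\kappa_1+\frac12\tr\ad|_{V_+}$ and the half-sum of the positive roots. Then $\hat F\delta=F(s(x),z(\chi+\kappa))\delta$ for all $F$. Only finitely many $\kappa$ occur, and $(**)$ follows.

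\smallskip\noindent{\it Step 5: the subalgebra $Z$ is central in $C$.}
Choose a connected open subset $X'\subset X$ on which $\psi\circ\mu'$ has a holomorphic lift $\chi$. For each $\kappa\in\Xi$ the points of $X'$ at which $\kappa$ satisfies $(**)$ form a closed analytic subset. Hence one $\kappa$ serves on all of $X'$. Put
$$\gamma=z(\chi+\kappa):X'\to\CC^\ell,\qquad\Phi=(s,\gamma):X'\to S\times\CC^\ell.$$
The map $z$ is finite, so by Lemma~\ref{Lfib} the generic rank of $\gamma$ is $d$. The ideal $I'=\{F\mid F\circ\Phi=0\}$ is prime, contains $I$, and meets $\OO(S)$ in zero. Let $e'$ be the transcendence degree of $K[z]/KI'$ over $K$. Components of $\gamma$ whose differentials are independent modulo $\mathrm ds$ are algebraically independent over $K$. Together with (\ref{upper}) this gives
$$e\ge e'\ge\operatorname{rk}\Phi-k\ge d-k\ge e.$$
Hence $I=I'$ and
\begin{equation}\label{equal}
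\operatorname{rk}\Phi=\operatorname{rk}\gamma=d=k+e.
\end{equation}

By the Jacobian criterion over $K$, the matrix $(\partial F/\partial z_i)_{F\in I}$ has a minor of order $\ell-e$ which is not in $I=I'$. So for generic $x\in X'$ the common kernel of the differentials $\mathrm dF$, $F\in I$, at $\Phi(x)$ has dimension at most $k+e$. It contains the image of $\mathrm d_x\Phi$ and hence coincides with it. By (\ref{equal}) this image projects injectively to $\CC^\ell$. Therefore the matrix $(\partial F/\partial s_j)_{F\in I}$ has rank $k$ at $\Phi(x)$. Thus there are $F_1,\dots,F_k\in I$ for which the elements $B_{ij}=\widehat{\partial F_i/\partial s_j}$ of $Z$ satisfy $\det(B_{ij})\ne0$.

Suppose that some element of $C$ does not commute with $\OO(S)$, that is, involves derivatives along $S$. Taking repeated commutators with the $s_j\in C$, we find an element $b=b_0+\sum b_j\partial_{s_j}$ of $C$ in which $b_0,\dots,b_k$ commute with $\OO(S)$ and $b_1,\dots,b_k$ are not all zero. Since $b$ commutes with the $\pi(z_i)$,
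$$0=[b,\hat F_i]=\sum_jb_jB_{ij}\qquad(1\le i\le k).$$
The $B_{ij}$ commute with each other, so $b_j\det(B_{ij})=0$ for $j\ge1$. This is impossible in the domain $\mathcal A$. Hence $\OO(S)$, and with it $Z$, is central in $C$.

\smallskip\noindent{\it Step 6: conclusion.}
Let $a\in C$ be nonzero. By Step 5 the $d+1$ functions $s_1,\dots,s_k,\bar a_1,\dots,\bar a_e,\bar a$ Poisson-commute. By $(*)$ and Step 3, $\bar a$ is algebraic over $K(\bar a_1,\dots,\bar a_e)$. So the domain $\gr C$ is algebraic over $\gr Z$.

Suppose that $a$ is not central in $C$. The integers $\deg[a,b]-\deg b$, where $b\in C$ and $[a,b]\ne0$, are bounded above by $\deg a$. Let $i$ be the largest of them. Then $\ad a$ induces a nonzero derivation of $\gr C$ of degree $i$ which vanishes on $\gr Z$. In characteristic zero this contradicts algebraicity.
\end{proof}
Propositions~\ref{Pab} and~\ref{Pheis} complete the induction, and Theorem~\ref{T2} is proved. We return to homogeneous spaces.

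\begin{proof}[Proof of Theorem~\ref{T1}]
Let $G$ be the simply connected complex group with Lie algebra $\g$. For $u\in\UU(\g)$ let $R_u$ be the corresponding left-invariant operator. Choose a small submanifold $M\subset G$ through the identity $o$ with $\g=\TT_oM\oplus\h$, and a small ball $\h^\circ\subset\h$ around zero. Restriction to $M$ identifies $\OO(M)$ with the space of functions $F$ on $M\exp\h^\circ$ such that $R_\eta F=\lambda(\eta)F$ for all $\eta\in\h$. The algebra $\g$ acts on this space by $(\xi F)(g)=\frac{d}{dt}F(e^{-t\xi}g)|_{t=0}$. We get a realization
$$\tau_\lambda(\xi)=v_\xi+\lambda(\vartheta_\xi),$$
where $v_\xi$ and $\vartheta_\xi:M\to\h$ do not depend on $\lambda$. For $\eta\in\h$ we have $v_\eta(o)=0$ and $\vartheta_\eta(o)=-\eta$. The map $u\mapsto R_u$ gives a homomorphism $D(\g,\h,\lambda)\to C(\tau_\lambda)$, which is injective by the Poincar\'e--Birkhoff--Witt theorem.

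The moment map of $\tau_\lambda$ identifies $\TT^*_oM$ with $-\Gamma_\lambda$. Let $x\in\TT_o^*M$ and $f=\mu(x)$. The space $E_x$ projects onto $\TT_oM$, and $\mathrm d\mu$ identifies the kernel of this projection with $\h\cdot f$. Hence
\begin{equation}\label{dimE}
\dim E_x=n+\dim\h\cdot f,\qquad\operatorname{rk}\omega|_{E_x}=\dim\g\cdot f.
\end{equation}
So $E_x$ is coisotropic exactly when $\dim\h\cdot f=\frac12\dim\g\cdot f$. For a Lagrangian triple this holds on an open subset of $\TT_o^*M$. The flows of the fields $H_\xi$ preserve $E$ and $\omega$, and spread this subset over an open subset of $\TT^*M$. Thus $\tau_\lambda$ is coisotropic.

Suppose that $\h$ acts by a character $\nu$ on a vector $w_0\ne0$ of a finite-dimensional $\g$-module. The function $w(g)=gw_0$ satisfies $R_\eta w=\nu(\eta)w$, and the left action of $\xi$ takes it to $-\xi\cdot w$. On $M$ this reads $v_\xi(w)+\xi\cdot w=-\nu(\vartheta_\xi)w$. Hence $\tau_{\lambda+\nu}-\tau_\lambda$ is a twist, and by linearity it is a twist for every $\nu\in\Lambda(\g,\h)$. By Theorem~\ref{T2} the algebra $C(\tau_{\lambda+\nu})$, which contains $D(\g,\h,\lambda+\nu)$, is commutative.
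\end{proof}

\begin{proof}[Proof of Corollary~\ref{Creal}]
By~\cite{Ko} the algebra in question embeds in $D(\g_\CC,\h_\CC,\pm\lambda+\nu)$, where $\nu$ is a multiple of $\tr\ad_{\g/\h}$ and the sign depends on conventions. The Lagrangian condition is unchanged when $\lambda$ is multiplied by a nonzero number, so Theorem~\ref{T1} applies. The last assertion follows from (\ref{dimE}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cexp}]
Write $\mathrm d\chi=\sqrt{-1}\,\lambda$, and let $\Gamma_\lambda$ be the real affine space. By a theorem of H.~Fujiwara~\cite{Fu}, the spectral measure class of $\mathrm{Ind}_H^G\chi$ is the image of the Lebesgue class on $\Gamma_\lambda$, and the multiplicity attached to a coadjoint orbit $O$ is the number of $H$-orbits in $O\cap\Gamma_\lambda$. Suppose that the triple is not Lagrangian. On a Zariski open subset of $\Gamma_\lambda$ the spaces $\g\cdot f\cap\h^\bot$ then form a distribution of rank $\dim\g\cdot f-\dim\h\cdot f>\dim\h\cdot f$. So through each $f$ in this subset passes a curve in $G\cdot f\cap\Gamma_\lambda$ which is nowhere tangent to the $H$-orbits. It meets infinitely many of them, contrary to the assumption. It remains to apply Corollary~\ref{Creal}.
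\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cres}]
a) Use the realizations constructed above for $\h=\fp$ and $\lambda=f|_\fp$. At the point $x\in\TT^*_oM$ with $\mu(x)=-f$ both numbers in (\ref{dimE}) equal $2n$. So $\mu$ is a symplectic isomorphism of a neighborhood of $x$ onto an open subset of the orbit of $-f$, and $\tau_\lambda|_\fk$ is coisotropic. By Theorem~\ref{T2} the centralizer of $\tau_{\lambda+\nu}(\fk)$ is commutative. The pairing $(F,u)\mapsto(R_uF)(o)$ identifies the formal power series at $o$ with the dual of the induced module. Hence the kernel of $\tau_{\lambda+\nu}:\UU(\g)\to\DD(M)$ is the image of $J$ under the principal antiautomorphism. So $(\UU(\g)/J)^\fk$ is antiisomorphic to a subalgebra of that centralizer.

b) The nonzero multiplicity spaces of a simple $(\g,\fk)$-module are simple $\UU(\g)^\fk$-modules~\cite[\S9.1]{Di}. By a) the action factors through a commutative algebra of at most countable dimension, so these spaces are one-dimensional.
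\end{proof}

\section{Appendix. Examples}
\begin{example}
Let $\g=\h\oplus\mathfrak m$ be a symmetric pair and $f\in\Gamma_0$. Both $\h$ and $\mathfrak m$ are isotropic for the form $f([\cdot,\cdot])$, so $(\g,\h,0)$ is Lagrangian. Theorem~\ref{T1} therefore contains the commutativity theorems of~\cite{Li}, \cite{Du1} and~\cite{CT} for symmetric spaces.
\end{example}
The next three examples are taken from~\cite[\S1.2]{To}.
\begin{example}
Let $\g$ be the three-dimensional Heisenberg algebra and $\h$ its center. The triple $(\g,\h,0)$ is Lagrangian, but $D(\g,\h,\nu)$ is a Weyl algebra for $\nu\ne0$. So some restriction on $\nu$ is needed in Theorem~\ref{T1}. Here $\Lambda(\g,\h)=0$.
\end{example}
\begin{example}
Extend the same Heisenberg algebra by a derivation $T$ with eigenvalues $1,1,2$, and let $\h=\CC T$. Then $D(\g,\h,\lambda)=\CC$ for all $\lambda$, while generically $\dim\h\cdot f=1$ and $\dim\g\cdot f=4$. So the converse of Theorem~\ref{T1} is false.
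\end{example}
\begin{example}\label{Ecenter}
Let $\g=\mathfrak{sl}_2$ with the standard basis $e,h,f$, and let $\h=\CC e$. The triple $(\g,\h,0)$ is Lagrangian and $D(\g,\h,0)=\CC[h]$. The image of the center of $\UU(\g)$ is only $\CC[(h+1)^2]$.
\end{example}
\begin{example}
The operators $\partial_y$, $y\partial_y-s$ and $y^2\partial_y-2sy$ on the plane with coordinates $y,s$ span a copy of $\mathfrak{sl}_2$. This realization has $m=d=1$ and is coisotropic. For its principal symbols $m=1$ and $d=0$. So the degeneration in the proof of Proposition~\ref{Pheis} can destroy coisotropy, and this is the reason for Steps 4 and 5.
\end{example}

\begin{thebibliography}{FLMM}
\bibitem[BF]{BF} A.~Baklouti, H.~Fujiwara, {\it Commutativit\'e des op\'erateurs diff\'erentiels sur l'espace des repr\'esentations restreintes d'un groupe de Lie nilpotent}, J. Math. Pures Appl. {\bf 83} (2004), 137--161.
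\bibitem[CT]{CT} A.~Cattaneo, C.~Torossian, {\it Quantification pour les paires sym\'etriques et diagrammes de Kontsevich}, arXiv:math/0609693.
\bibitem[ChG]{ChG} N.~Chriss, V.~Ginzburg, {\it Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[CoG]{CoG} L.~Corwin, F.~Greenleaf, {\it Commutativity of invariant differential operators on nilpotent homogeneous spaces with finite multiplicity}, Comm. Pure Appl. Math. {\bf 45} (1992), 681--748.
\bibitem[Di]{Di} J.~Dixmier, {\it Enveloping algebras}, Amer. Math. Soc., 1996.
\bibitem[Du1]{Du1} M.~Duflo, {\it Op\'erateurs diff\'erentiels invariants sur un espace sym\'etrique}, C. R. Acad. Sci. Paris S\'er. A {\bf 289} (1979), 135--137.
\bibitem[Du2]{Du2} M.~Duflo, in: {\it Open problems in representation theory of Lie groups} (Katata, 1986), edited by T.~Oshima, 1--5.
\bibitem[Fu]{Fu} H.~Fujiwara, {\it Repr\'esentations monomiales des groupes de Lie r\'esolubles exponentiels}, in: The orbit method in representation theory, Progr. Math. {\bf 82}, Birkh\"auser, 1990, 61--84.
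\bibitem[FLMM]{FLMM} H.~Fujiwara, G.~Lion, B.~Magneron, S.~Mehdi, {\it A commutativity criterion for certain algebras of invariant differential operators on nilpotent homogeneous spaces}, Math. Ann. {\bf 327} (2003), 513--544.
\bibitem[Ki]{Ki} M.~Kitagawa, {\it Uniformly bounded multiplicities, polynomial identities and coisotropic actions}, preprint, 2021.
\bibitem[Kn]{Kn} F.~Knop, {\it A Harish-Chandra homomorphism for reductive group actions}, Ann. of Math. {\bf 140} (1994), 253--288.
\bibitem[Ko]{Ko} T.~Koornwinder, {\it Invariant differential operators on nonreductive homogeneous spaces}, arXiv:math/0008116.
\bibitem[Li]{Li} A.~Lichnerowicz, {\it Op\'erateurs diff\'erentiels invariants sur un espace homog\`ene}, Ann. Sci. \'Ecole Norm. Sup. {\bf 81} (1964), 341--385.
\bibitem[MS]{MS} A.~Magazev, I.~Shirokov, {\it Integration of geodesic flows on homogeneous spaces: the case of a wild Lie group}, arXiv:math-ph/0703064.
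\bibitem[Pe]{Pe} A.~Petukhov, {\it Bounded reductive subalgebras of $\mathfrak{sl}_n$}, Transform. Groups {\bf 16} (2011), 1173--1182.
\bibitem[Ry1]{Ry1} L.~Rybnikov, {\it On the commutativity of weakly commutative Riemannian homogeneous spaces}, Funct. Anal. Appl. {\bf 37} (2003), 114--122.
\bibitem[Ry2]{Ry2} L.~Rybnikov, {\it Weakly commutative homogeneous spaces with reductive stabilizer}, Russian Math. Surveys {\bf 59} (2004), 798--799.
\bibitem[Sh]{Sh} I.~Shirokov, {\it Harmonic variables for Laplace operators on homogeneous spaces}, arXiv:2607.14132.
\bibitem[To]{To} C.~Torossian, {\it Applications de la bi-quantification \`a la th\'eorie de Lie}, arXiv:0711.3553.
\bibitem[Vi]{Vi} \`E.~Vinberg, {\it Commutative homogeneous spaces and co-isotropic symplectic actions}, Russian Math. Surveys {\bf 56} (2001), 1--60.
\bibitem[VY]{VY} \`E.~Vinberg, O.~Yakimova, {\it Complete families of commuting functions for coisotropic Hamiltonian actions}, arXiv:math/0511498.
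\end{thebibliography}
\end{document}
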